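\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ot}{\tilde O}

\title{Exact Shortest Paths on Polyhedral Surfaces of Any Genus\\ in $\Ot(n^{3/2})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes the exact distances from a source to all vertices of a polyhedral surface with $n$ triangles in $n^{3/2}\log^{O(1)}n$ arithmetic operations. The surface may be nonconvex and of any genus, and the bound does not depend on the shape of the triangles. The best bound with a complete published proof has been $O(n^2)$ since 1990.
First, we run Dijkstra's algorithm with functions as labels on a random sample of the edges. Neighboring labels certify that they can jump from one sampled edge to the next, and all but $O(n)$ labels receive such a certificate.
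Second, we propagate the remaining labels triangle by triangle, and we show how to prune them although most of their competitors are never computed.
\end{abstract}

\section{Introduction}

The discrete geodesic problem asks for shortest paths on a surface made of triangles. It arises in route planning on terrains and in geometry processing. Between two vertices, a shortest path becomes a line segment when the triangles that it crosses are unfolded into the plane. Hence the distance from the source, restricted to an edge, is a minimum of simple functions, one for each relevant unfolding. The classical algorithms \cite{MMP,CH} pass these functions from edge to edge. There can be $\Theta(n)$ of them on each of $\Theta(n)$ edges, so a subquadratic algorithm cannot afford to write them down.

We start from an idea that Ahrens, Henke, Rabenstein, and Vygen \cite{AHRV} used for grid graphs in chip design. They cut the grid into tiles and label only the segments between tiles. Each segment stores its non-dominated functions together with their intervals. A heap orders the functions by their least relevant value, and a function crosses a whole tile in one step.

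A surface offers no such tiles, and for large genus it need not have small separators. We therefore choose the labeled edges at random and discover the strips of triangles between them during the search. If two neighboring functions both survive through a known strip, each of them keeps the other away from one side of it. A function that is protected on both sides can cross the strip in one step. All but $O(n)$ functions turn out to be protected in time.

The other functions must be moved one triangle at a time. The difficulty is that they may be dominated by functions that have jumped over the triangle in question. We look for these hidden competitors by random probing. Whenever we are likely to miss one, we can expect to discard a useless strip, and there are only $O(n)$ strips.

\subsection{Problem statement}

We are given a connected orientable surface $\Sigma$, possibly with boundary, as a simplicial complex of $n$ nondegenerate triangles in $\mathbb R^3$. We are also given a vertex $s$. For every vertex $v$ we want the length $d(v)$ of a shortest path from $s$ to $v$ on $\Sigma$. We make no general position assumption. Note that every edge is a shortest path between any two of its points.

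As in \cite{MMP,CH}, we use a real RAM with arithmetic, comparisons, and square roots at unit cost. We also draw random numbers. The notation $\Ot$ hides factors polylogarithmic in $n$.

\subsection{Previous work and our results}

O'Rourke, Suri, and Booth \cite{OSB} gave an $O(n^5)$ algorithm for nonconvex surfaces. Mitchell, Mount, and Papadimitriou \cite{MMP} achieved $O(n^2\log n)$ with their continuous Dijkstra method, and Chen and Han \cite{CH} achieved $O(n^2)$. Kapoor \cite{Kap} announced $O(n\log^2n)$ in a conference paper; see also \cite{OR}. The details of that algorithm have not been published, as Wang \cite{Wang} recently noted again.

Running time $O(n\log n)$ is known for planar polygonal domains \cite{HSu}, for convex polyhedra \cite{SS}, and for certain realistic polyhedra \cite{Sch}. These algorithms rely on a subdivision of the ambient space. For general surfaces of genus zero, constant-factor approximations can be computed in subquadratic time \cite{VA}.

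We compute all distances exactly in $\Ot(n^{3/2})$ time, with high probability; see Theorem~\ref{thm:main} and Table~\ref{tab}. No parameter other than $n$ enters the bound. We do not reach the near-linear bound announced in \cite{Kap}, and we use no claim from that paper.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
Surface & Running time & Reference\\ \hline
convex & $O(n\log n)$ & \cite{SS}\\
general & $O(n^2\log n)$ & \cite{MMP}\\
general & $O(n^2)$ & \cite{CH}\\
general & $O(n\log^2 n)$, announced without full details & \cite{Kap}\\
general & $\Ot(n^{3/2})$, randomized & Theorem~\ref{thm:main}
\end{tabular}
\caption{Exact algorithms for single-source shortest paths on a surface with $n$ triangles.\label{tab}}
\end{table}

Several ingredients come from earlier work. Windows, and the separate treatment of the two sides of an edge, go back to \cite{MMP}. Lemmas~\ref{lem:dom} and~\ref{lem:solid} are versions of the ``one angle, one split'' principle of \cite{CH}. Paths that cross the same edges are also grouped in \cite{Kap,SS}. Hitting all long shortest paths by a random sample is due to Ullman and Yannakakis \cite{UY}.

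Sections~\ref{sec:gates} and~\ref{sec:labels} introduce the functions and the way we store them. Section~\ref{sec:jump} develops the jumps. We describe the algorithm in Section~\ref{sec:alg} and analyze it in Sections~\ref{sec:correct} and~\ref{sec:time}.

\section{Distances at gates}\label{sec:gates}

A \emph{gate} is an edge between two triangles, together with a direction in which to cross it. There are at most $3n$ gates. Left and right refer to a traveler who crosses the gate, and we order its points from left to right. The \emph{apex} of a gate is the third vertex of the triangle behind it. The two other sides of this triangle are its left and right \emph{exit}, if they are not on the boundary. A \emph{sleeve} is a sequence of gates, each an exit of the previous one. Unfolding its triangles gives a flat disc, which may overlap itself in the plane.

A \emph{forward path} starts at a vertex $u$ of the triangle in front of a sleeve and traverses the closed triangles of the sleeve in order. It ends on the last gate or in the triangle behind it. It may bend, touch vertices, and run along gates. Its \emph{length} always includes the term $d(u)$, so it is the length of an actual path from $s$. A forward path is \emph{optimal} if no shorter one has the same last gate and the same endpoint. For a point $x$ of a gate $g$, let $D_g(x)$ be the length of an optimal path to $x$ with last gate $g$. Such a path exists: a repeated gate can be avoided by walking along it, so only finitely many sleeves matter. The function $D_g$ is continuous.

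\begin{lemma}\label{lem:exchange}
Let $\pi$ be an optimal path and $z$ a point of $\pi$ that is neither a vertex nor its end. Let $\pi'$ be a forward path to $z$ such that $\pi'$ followed by the rest of $\pi$ is a forward path. Then $\pi'$ is longer than the part of $\pi$ up to $z$, or it is equally long and arrives in the same direction.

In particular, two optimal paths do not cross inside a triangle that they enter through the same gate or leave through the same gate. An optimal path does not cross the interior of a gate twice.
\end{lemma}
\begin{proof}
Otherwise the combined path is shorter than $\pi$, or it is equally long and has a bend at $z$ that can be cut short. In the second claim, both ways of combining the two paths give forward paths. In the third, walking along the gate costs no more and creates a bend.
\end{proof}

A \emph{window} $w$ at a gate $g$ consists of a vertex $u$, its \emph{root}, and a sleeve that begins with a gate opposite to $u$ and ends with $g$. Let $\sigma_w$ be the unfolded image of $u$, and write
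\[ w(y)=d(u)+|\sigma_w y| \]
for points $y$ of the unfolding. The \emph{cone} of $w$ is the open interval of all $x\in g$ for which the segment $\sigma_wx$ crosses each gate of the sleeve in its interior. We require it to be nonempty. These segments and their extensions are the \emph{rays} of $w$. The endpoints of the cone give \emph{limit rays}. Omitting the last gate yields the \emph{parent} of $w$, so a window has at most two \emph{children}. In addition, each endpoint $v$ of $g$ defines an \emph{edge window} $x\mapsto d(v)+|vx|$, whose cone is the whole interior of $g$. Edge windows have neither parents nor children.

All these functions are convex on $g$. A ray determines its window, since we can trace it back to the first vertex. Hence two different windows at $g$ have different slopes at each common point of their cones, and their difference is strictly monotone there.

We call $w$, and its ray to $x$, \emph{tight} at $x$ if $x$ is in the cone and $w(x)=D_g(x)$. An optimal path is straight except at vertices, so some window is tight at every interior point of $g$. A window is \emph{solid} if it is tight on an open interval. Let $T_w$ be the interior of the set on which $w$ is tight.

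\begin{lemma}\label{lem:dom}
Let $y<y'$ lie in the closed cone of a window $w$ at $g$. Let $\pi$ be a forward path to $y\in g$ of length at most $w(y)$ that is straight except at vertices. Suppose that $\pi$ arrives from the right of the ray of $w$, possibly along $g$. Then $w(y')>D_g(y')$. Unless $w$ is an edge window, $\pi$ meets the ray to $y'$ at a point $z$ where it is strictly shorter than $w(z)$. The same holds with left and right exchanged.
\end{lemma}
\begin{proof}
The triangle $\sigma_wyy'$ is flat and has no vertex in its interior. Traced backwards from $y$, the path $\pi$ runs in this triangle until it meets the side $\sigma_wy'$ at some point $z$. Its length there is at most $w(y)-|zy|<w(z)$. Continuing from $z$ along the ray gives a forward path to $y'$ that is shorter than $w(y')$. If $w$ is an edge window, follow $\pi$, walk on to $y'$, and cut the bend.
\end{proof}

\begin{lemma}\label{lem:solid}
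For the solid windows at a gate, the sets $T_w$ are disjoint intervals whose closures cover the gate. The solid windows other than edge windows form a forest under the parent relation. It has at most $6n$ leaves, and each path from a root to a leaf visits each gate at most once.
\end{lemma}
\begin{proof}
Let $w$ be tight at $x_1<x_2$, and let $x$ lie between them. For an edge window, $x$ is tight because parts of optimal paths are optimal. Otherwise, a tight ray to $x$ is trapped between the two rays of $w$ by Lemma~\ref{lem:exchange}, so it belongs to $w$. If the left edge window were tight at $x$, it would be tight at $x_1$, and hence larger than $w$ at $x$. The right edge window is excluded likewise. Thus $T_w$ is an interval. Only finitely many windows are tight anywhere, and two of them agree in at most one point of their cones. This gives the first claim.

A tight ray is tight at all its earlier gates, so parents of solid windows are solid. The forest has at most $3n$ roots. Suppose that two windows at one gate each had two solid children. Then a tight ray of the left window to the right exit would cross a tight ray of the right window to the left exit. So the forest branches at most once per gate. The last claim follows from Lemma~\ref{lem:exchange}.
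\end{proof}

A \emph{true ray} of a solid window $w$ is an optimal path that follows a ray or limit ray of $w$ through a point of $\overline{T_w}$ and continues straight. A \emph{bid} for a gate $g$ is a forward path with last gate $g$ that ends at the apex and is straight except at vertices. A \emph{side bid} consists of the edge from an endpoint of $g$ to the apex.

\begin{lemma}\label{lem:bid}
For every optimal bid for $g$, there is one with the same final direction that is a side bid or a true ray of a solid window at $g$. For each vertex $v\ne s$, either $d(v)=d(u)+|uv|$ for a neighbor $u$, or $d(v)$ is the length of an optimal bid for a gate with apex $v$.
\end{lemma}
\begin{proof}
Suppose that the last segment of the bid crosses $g$ at an interior point $x$. Choose a solid window $b$ with $x\in\overline{T_b}$. By Lemma~\ref{lem:exchange}, its ray or limit ray arrives at $x$ in the direction of the bid, so it continues to the apex. For the second claim, consider the last segment of a shortest path to $v$.
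\end{proof}

\section{Labels on a single gate}\label{sec:labels}

A \emph{label} is a window $w$ together with an open subinterval $J_w$ of its cone. We store only $\sigma_w$, the distance of the root, and $J_w$. The label is \emph{valid} if $T_w\subseteq J_w$. All our labels will be valid. As in \cite{AHRV}, each gate keeps a sorted list of labels with disjoint intervals.

\begin{lemma}\label{lem:list}
Valid labels can be inserted into the list of a gate in amortized time $\Ot(1)$ each, such that all labels stay valid, their intervals stay disjoint, and every solid window that has been inserted has exactly one label.
\end{lemma}
\begin{proof}
Compare the new label with the median of the old labels that overlap it. If both have the same point $\sigma$, they share a ray and hence belong to the same window. Then we discard the new label.

Otherwise one of them, say $w$, arrives from the left of the other one, $w'$, throughout the overlap, and $w-w'$ increases there. If the two functions cross at a point $y$ of the overlap, we remove everything right of $y$ from $J_w$ and everything left of $y$ from $J_{w'}$. If $w>w'$ throughout, we cut $J_w$ off at the left end of the overlap. If $w<w'$ throughout, we cut $J_{w'}$ off at its right end. By Lemma~\ref{lem:dom}, both labels stay valid. Labels with empty intervals are removed.

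Now the two intervals are disjoint. Either one of the labels has disappeared, or the number of old labels that overlap the new one has been halved. We repeat until there is no overlap.
\end{proof}

The \emph{time} of a label is the infimum of $w$ on $J_w$. Its \emph{slope} is the absolute value of the derivative of $w$ at the point of $\overline{J_w}$ where this infimum is attained. The time and slope of a solid window are defined in the same way, with $T_w$ in place of $J_w$. In lexicographic order, the pair (time, slope) of a valid label is at most that of its window.

\begin{lemma}\label{lem:order}
The pair (time, slope) of a solid window is lexicographically larger than that of its parent.
\end{lemma}
\begin{proof}
Lengths increase along tight rays, so the time cannot decrease. It stays the same only if both infima are attained at the common endpoint $v$ of the two gates. Then each slope is the cosine of the angle at $v$ between the gate and the limit ray. Nearby rays cross the gate of the parent first, so this angle is smaller for the child.
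\end{proof}

\section{Jumping from portal to portal}\label{sec:jump}

Let $L=\lceil\sqrt n\,\rceil$. We make each gate a \emph{portal} independently with probability $\min\{1,4\ln n/L\}$. The other gates are \emph{ordinary}. The sample is \emph{good} if there are at most $48\sqrt n\ln n$ portals and no sleeve of a solid window contains $L$ consecutive ordinary gates.

The first condition fails with probability at most $1/4$. By Lemma~\ref{lem:solid}, the forest has at most $18n^2$ windows, and the gates of each of them are distinct. So the second condition fails with probability at most $18n^2\cdot n^{-4}$. Thus the sample is good with probability at least $2/3$ for large $n$. Until the proof of Theorem~\ref{thm:main} we assume that it is. Then there are $\Ot(n^{3/2})$ solid windows at portals.

A \emph{passage} is a sleeve without repeated gates that leads from a portal to another portal through at most $L$ ordinary gates. For each window of the forest that lies at a portal and has a solid descendant at a next portal, choose one tight ray to such a descendant. A \emph{block} is a maximal set of consecutive solid windows at one portal whose chosen rays use the same passage. We write $\kappa_B$ for the passage of a block $B$. A window without a chosen ray is a block of its own. Edge windows are ignored here. Blocks occur only in the analysis.

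\begin{lemma}\label{lem:blocks}
There are $O(n)$ blocks in total.
\end{lemma}
\begin{proof}
A window without a chosen ray leads to a leaf of the forest before the next portal. So there are at most $6n$ such windows. Consider two consecutive chosen rays at a portal that use different passages. They run together up to some gate $g$ and then take different exits. A chosen ray that crossed $g$ between them would be trapped between them all the way back to the portal, which is impossible. Hence they are the last chosen ray at $g$ that turns left and the first one that turns right. So every gate accounts for at most one such pair.
\end{proof}

Let $w$ be a label at the first gate of a passage $\kappa$, and consider the unfolded triangles between its first and its last gate. Let $K(w)$ be the interval of the last gate that is reached by rays through $J_w$ that follow $\kappa$. For a point $y$ of $\kappa$, let $\Phi_w(y)$ be the least length of a path that follows a ray or limit ray of $w$ to a point of $\overline{J_w}$ and then continues inside $\kappa$ to $y$.

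The \emph{left wall} of $\kappa$ is the shortest path in $\kappa$ between the left endpoints of its first and last gate. The right wall is defined likewise. The left and right \emph{alarm time} of $w$ in $\kappa$ are the minima of $\Phi_w$ on the two walls.

For two labels of the same list, we say that $w$ \emph{loses} to $w'$ in $\kappa$ if $\Phi_{w'}(y)<w(y)$ for all $y\in K(w)$. This includes the case $K(w)=\emptyset$. The passage \emph{can link} two labels if neither loses to the other. To evaluate these notions we need one ingredient.

\begin{theorem}[\cite{GH}]\label{thm:gh}
A triangulated simple polygon with $m$ vertices can be preprocessed in $O(m)$ time such that the shortest path between two query points, represented as a search tree, and its length are found in $O(\log m)$ time.
\end{theorem}

This structure works on the triangulation, so it is immaterial whether the polygon overlaps itself (cf.\ \cite{HSn}).

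\begin{lemma}\label{lem:ops}
After $\Ot(L)$ preprocessing of a passage, we can compute $K(w)$, a value $\Phi_w(y)$, and both alarm times, and decide whether $w$ loses to $w'$, in $\Ot(1)$ time.
\end{lemma}
\begin{proof}
Attach the triangle spanned by $\sigma_w$ and $J_w$ to the passage. Up to a constant, $\Phi_w$ is the distance from $\sigma_w$ in the resulting flat disc. We obtain $\Phi_w(y)$ by a tangent search on the shortest paths from $y$ to the two ends of $J_w$. The interval $K(w)$ is obtained from the tangents to the walls. A flat disc is a CAT(0) space, so $\Phi_w$ is convex along each wall \cite[Chapter II.2]{BH}. Binary search gives the alarm times.

Let $w$ be left of $w'$, and let $y<y'$ lie in $K(w)$. The path that defines $\Phi_{w'}(y)$ crosses the ray of $w$ to $y'$. Exchanging their final parts gives $\Phi_{w'}(y')+w(y)<\Phi_{w'}(y)+w(y')$. So $\Phi_{w'}-w$ is strictly monotone on $K(w)$, and one evaluation decides whether $w$ loses.
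\end{proof}

To find a passage for two labels $w$ and $w'$, with $w$ on the left, we \emph{trace} them. Starting at their portal, we maintain for both labels the interval of rays that follow the sleeve built so far. If exactly one exit is reached by both labels, we take it. If both exits are reached by both labels, we turn left if and only if $w'$ has the smaller value at the apex. We stop at the first portal. We give up if there is no common exit, if a gate repeats, or if we exceed $L$ ordinary gates. This takes $\Ot(L)$ time.

\begin{lemma}\label{lem:link}
Let $w$ and $w'$ be solid windows with valid labels at a portal, with $w$ left of $w'$.
\begin{enumerate}
\item[(a)] A window with a tight ray through $\kappa$ never loses in $\kappa$.
\item[(b)] If $\kappa$ can link $w$ and $w'$, then no true ray of $w$ meets the right wall while it is in $\kappa$, and no true ray of $w'$ meets the left wall.
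\item[(c)] If $w$ and $w'$ belong to the same block $B$, then $\kappa_B$ is the one and only passage that can link them, and tracing finds it.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $\Phi$ is the length of a forward path.

For (b), there is a ray $\rho'$ of $w'$ through $\kappa$ to a point $y'$ with $w'(y')\le\Phi_w(y')$. A true ray of $w$ starts left of $\rho'$. To meet the right wall, it must first cross $\rho'$ at a point $z$. We have $w'(y')\le w(z)+|zy'|$, and hence $w'(z)\le w(z)$. This contradicts Lemma~\ref{lem:exchange}. The other claim is symmetric.

For (c), the passage $\kappa_B$ can link them by (a). Let $\rho'$ be the chosen ray of $w'$, and consider a gate at which $\kappa_B$ turns left; the other case is symmetric. Any ray through $J_w$ that follows $\kappa_B$ to this gate and then reaches the apex $p$ or the right exit crosses $\rho'$ at some point $z$. By Lemma~\ref{lem:exchange}, $w'(z)<w(z)$. Hence $w$ loses in every passage that branches off here. Moreover, if both labels reach both exits, then $w'(p)\le w'(z)+|zp|<w(p)$ for the ray to $p$, so tracing turns left.
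\end{proof}

Part (b) does not mention the intervals of the labels. So its conclusion remains true when these shrink later.

\section{The algorithm}\label{sec:alg}

The algorithm processes events from a heap in lexicographic order of their keys. A label at a portal has the key (time, slope). All other events have the key (time, $-1$). These are labels at ordinary gates, alarms, and \emph{proposals} of a distance for a vertex. Every label except for an edge window enters the heap when it is inserted, and its key is updated when its interval shrinks. A new event may have a smaller key than the current one; it is then simply processed first. We start with the proposal $0$ for $s$ and stop when the heap is empty.

\paragraph{Links and runs.}
A label at a portal is \emph{accepted} when it is taken from the heap. Each portal keeps the \emph{sequence} of its accepted windows from left to right. Two neighbors in this sequence may be joined by a \emph{link}, which carries a passage that could link them when it was created. The links are partitioned into \emph{runs}. A run is a chain of consecutive links with the same passage. A run \emph{vanishes} when it has no link left. We name passages by nodes of a trie, so that they can be compared in constant time.

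When we create a link with passage $\kappa$, we do two things for each of its windows $w$. We insert the descendant of $w$ at the last gate of $\kappa$, with the interval $K(w)$. We also put the left and right alarm of $(w,\kappa)$ into the heap, unless this was done before. An alarm has \emph{rung} once it has been taken from the heap.

An accepted window $w$ is \emph{safe in $\kappa$} if it has a link with passage $\kappa$ and, on each of its two sides, it has such a link or the alarm of $(w,\kappa)$ for that side has not rung. To \emph{check} $w$ means to release it, as described below, if it is safe in no passage and has been neither released nor deleted.

\paragraph{Events.}
Each gate records the leftmost and the rightmost among the shortest bids found so far. The operations are as follows.

\begin{description}
\item[(settle)] The first proposal for a vertex $v$ that is taken from the heap fixes $d(v)$. Propose $d(v)+|vv'|$ to all neighbors $v'$. For each gate with endpoint $v$, record the side bid, and insert the edge window if the gate is a portal. At each gate that leaves a triangle opposite to $v$, insert the window with root $v$ and the whole gate as its interval.

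\item[(expand)] To expand a label $w$, test whether a ray or limit ray through $\overline{J_w}$ hits the apex. If so, record this bid and propose its length to the apex. Then insert the children of $w$ with the intervals reached through $J_w$, if these are nonempty. Omit a child whose sleeve ends with $L$ ordinary gates.

\item[(step)] Suppose that a label at an ordinary gate is taken from the heap. If it was inserted as one of two children of a window $w$ at a gate $g$, inspect $g$ as described below. A right child is \emph{outbid} if the rightmost recorded bid for $g$ is not longer than the ray of $w$ to the apex and arrives from the right of it. The rule for left children is symmetric. If the label is outbid, remove it. Otherwise expand it.

\item[(accept)] Suppose that a label $w$ at a portal is taken from the heap. Insert $w$ into the sequence. If it falls into a link of a run $R$, call the windows of $R$ other than its first and last one \emph{inner}. As long as a neighbor of $w$ is inner and loses to $w$ in the passage of $R$, \emph{delete} this neighbor from the sequence; its label stays in the list. Remove the links whose windows are no longer neighbors. Link each of the two new pairs in $R$ if possible.

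In any case, let each new pair that is still unlinked join the run of an adjacent pair if possible, until nothing changes. If $R$ has fallen into two parts, they become two runs. Check $w$, and then its neighbors.

\item[(alarm)] When an alarm of $(w,\kappa)$ rings, check $w$.

\item[(release)] To release $w$, expand it. Trace each unlinked pair of neighbors that contains $w$. If the passage found can link the pair, start a new run with this link.
\end{description}

\paragraph{Families.}
A \emph{seed} is a released window, or a window without parent at an ordinary gate. Its \emph{family} consists of the seed and its descendants before the next portal. We maintain the following invariant: \emph{the rays of a label that still waits in the heap at an ordinary gate pass through the intervals of all its ancestors in the family.}

The waiting labels of a family occupy disjoint ranges of directions, and we keep them in a search tree. When an interval in the family is shortened, we remove the lost directions from the waiting labels. This removes some of them and shortens at most two, so it takes amortized time $\Ot(1)$.

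\paragraph{Inspections.}
We order the runs whose passages go through a gate $g$ and continue beyond it. To compare two of them, follow their passages backwards. If they enter some triangle through different sides, these sides determine which run is on the left. Otherwise they start at the same portal, and their positions there decide. A new run is inserted into the search trees of its gates one after the other, each time using the order at the previous gate. This takes $\Ot(L)$ time. Within the same time we store, for each gate of the passage, the unfolding and the interval of the first portal from which the apex is visible. Each gate also keeps the runs that turn left and those that turn right in separate trees.

To \emph{inspect} $g$, number the runs that turn left at $g$ by $1,\dots,m$ from right to left. Let $b$ be the rightmost window of such a run. If a ray or limit ray through $\overline{J_b}$ follows the passage to $g$ and hits the apex, we call it the \emph{bid of the run}. Draw a number $k$ with probability $1/(kH_m)$, where $H_m=\sum_{i\le m}1/i$. Record the bids of the runs $1$ and $k$, if they exist.

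Suppose that run $k$ has a bid $\beta$, and let $a$ be the rightmost window of a run with a smaller number. Every ray through $J_a$ that follows the passage of its run crosses $\beta$ in the common part of the two passages. Indeed, the ray starts right of $\beta$ and passes left of the apex. We say that $\beta$ \emph{cuts} $a$ if it is strictly shorter at each of these crossings. This can be decided in $\Ot(1)$ time. A window that is cut has no tight ray through the passage of its run.

We now go through the runs $1,\dots,k-1$ in this order and remove their rightmost links, one by one. We stop as soon as the rightmost window of the current run is not cut by $\beta$. Then we treat the runs that turn right symmetrically. Finally, we check all windows that have lost a link.

\section{Correctness}\label{sec:correct}

No operation removes a point of $T_w$ from a label. For insertions this is Lemma~\ref{lem:list}. An outbid child is nowhere tight by Lemma~\ref{lem:dom}, applied with the apex as $y$. Shortening within a family is harmless because a tight ray is tight at all earlier gates. No solid child is omitted because the sample is good.

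Between events, every accepted window is safe, released, or deleted. A deleted window once had links with the same passage on both sides. By Lemma~\ref{lem:link}(b), its true rays never meet a wall of that passage.

The \emph{origin} of a window is the last window at a portal among itself and its ancestors, if there is one. We give a solid window the key that a label with interval $T_w$ would have, and a vertex $v$ the key $(d(v),-1)$. In the next lemma, windows are not edge windows.

\begin{lemma}\label{lem:timely}
When an event with key $k$ is taken from the heap, the following hold.
\begin{enumerate}
\item[(a)] Every vertex with key less than $k$ has been settled, and all settled values are correct.
\item[(b)] Every solid window at an ordinary gate with key less than $k$ has been expanded, unless it has an origin that has not been released.
\item[(c)] Every solid window at a portal with key at most $k$ has been inserted. If its key is less than $k$, it has been accepted.
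\end{enumerate}
The same holds with $k=\infty$ when the algorithm stops.
\end{lemma}
\begin{proof}
We use induction over the events. Proposals are lengths of paths, so the first part of (a) ensures that a vertex settled by the current event gets the correct value. Suppose that some claim fails. Take a vertex or window of least key for which it fails, and among these one with the shortest sleeve. Once a solid window has been inserted, its label stays in the heap with a key at most its own until it is processed. So it suffices to show that the window has been inserted or, for a vertex, that the correct proposal has been made.

Consider a window $x$. If it has no parent, its root has a smaller key and has been settled. If its parent has no origin or a released origin, then the parent has been expanded, by the choice of $x$ and Lemma~\ref{lem:order}. This covers (b).

In the remaining case of (c), the parent has an origin $x_0$ that has not been released. By Lemma~\ref{lem:order}, $x_0$ has a smaller key than $x$ and has been accepted. So it is safe in a passage $\kappa$, or it was deleted from a run with passage $\kappa$. All alarms up to and including the time of $x$ have rung, because their keys are less than $k$. Hence the true ray that attains the time of $x$ meets no wall of $\kappa$: on each side, this is excluded by Lemma~\ref{lem:link}(b) or by an alarm that has not rung. Thus $x$ is the descendant of $x_0$ through $\kappa$, and it was inserted when the link was created.

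Finally, consider a vertex $v\ne s$ and apply Lemma~\ref{lem:bid}. If $d(v)$ is attained along an edge, it was proposed by a neighbor. Otherwise it is attained by a true ray of a solid window $b$, whose time is less than $d(v)$. If $b$ has no origin or a released origin, it has been expanded and has proposed $d(v)$. If not, its origin has been accepted, and we see as before that this true ray meets no wall of a passage $\kappa$. But the ray reaches a vertex before it passes another portal, a contradiction.
\end{proof}

In particular, all distances are computed correctly. For the running time we also need that the lists at the portals are exact.

\begin{lemma}\label{lem:exact}
Only solid windows are accepted, each of them once. If an event of time $t$ is taken from the heap, $w$ is a label at a portal $g$, and $x\in J_w$ satisfies $D_g(x)<t$, then $w$ is tight at $x$.
\end{lemma}
\begin{proof}
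Let $w$ be accepted with key $k$, attained at the point $x\in\overline{J_w}$. Let $w^*$ be the solid window that is tight just beside $x$, on a side that belongs to $J_w$. Since $w^*\le w$ there, the key of $w^*$ is at most $k$. By Lemma~\ref{lem:timely} it has been inserted; for an edge window, use part (a). The intervals of the list are disjoint and $T_{w^*}\subseteq J_{w^*}$, so $w$ is the label of $w^*$.

For the second claim, the solid window that is tight just beside $x$ has time less than $t$. So it has been inserted, and again it must be $w$.
\end{proof}

\section{Running time}\label{sec:time}

We first bound the number of operations that cost $\Ot(L)$ time.

\begin{lemma}\label{lem:release}
Only $O(n)$ windows are released, and only $O(n)$ runs are created.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:blocks}, it suffices to charge $O(1)$ releases and $O(1)$ splits of runs to each block $B$. By Lemma~\ref{lem:exact}, the accepted windows of $B$ are consecutive in the sequence. A \emph{$B$-pair} is a pair of neighbors that both belong to $B$. By Lemma~\ref{lem:link}(c), it can always be linked by $\kappa_B$, and by no other passage.

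A window with a chosen ray is never deleted. Indeed, by Lemma~\ref{lem:link}(b) it can be inner only in a run with passage $\kappa_B$, and there it does not lose. Nor is it cut in $\kappa_B$. So a link of a $B$-pair disappears only if a new window of $B$ falls into it, and then both new pairs are linked.

\emph{Alarms.} We claim that when the right alarm of $(w,\kappa_B)$ rings for $w\in B$, every $w'\in B$ to the right of $w$ has been accepted. Let $\tau$ be the alarm time, attained by a path that passes the portal at $\xi$. Let the chosen ray $\rho'$ of $w'$ pass the portal at $x'\in T_{w'}$.

If $\xi<x'$, the path crosses $\rho'$ before it meets the wall. As $\rho'$ is tight, we get $w'(x')<\tau$. If $\xi\ge x'$, then $x'$ lies between $T_w$ and $\xi$. By convexity, $w'(x')<w(x')\le\max\{\tau,t_w\}$, where $t_w$ is the time of $w$. In both cases Lemma~\ref{lem:timely}(c) proves the claim. Left alarms are symmetric.

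\emph{Releases.} Let $f$ be the first accepted window of $B$. By the claim, a window of $B$ other than $f$ and the two outermost ones is safe whenever all its $B$-pairs are linked. Call a window \emph{attached} if one of its $B$-pairs is linked. It then stays attached. Call $f$ and the first accepted window of $B$ on either side of $f$ \emph{exceptional}.

We show inductively that the acceptance of any other window $w\in B$ ends with all $B$-pairs of $w$ linked. If one of its neighbors in $B$ is attached, they are linked before any check. Otherwise these neighbors are exceptional. If there are two, then $w$ is released unless its pairs are already linked, and tracing links them. If there is only one, say $a$, then $a\ne f$, and $a$ now has two neighbors in $B$. It has not been released before, since this would have attached it. So unless its pair with $w$ has been linked, it has no link at all and is released, which links the pair.

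Each time this second case occurs, an exceptional window becomes attached. So it occurs at most three times. Hence at most eight windows of $B$ are released: two outermost ones, three exceptional ones, and three more.

\emph{Splits.} Suppose that the acceptance of $w\in B$ splits a run $R$ with passage $\kappa$. Say that the pair of $w$ and its right neighbor $b$ is not linked in $R$, although $R$ has links on both sides of this pair. Then $b$ is inner. It was not deleted, so it is $w$ that loses, and $w$ has no tight ray through $\kappa$. Hence no $B$-pair is or was a link of $R$.

If two windows of $B$ had been accepted earlier, they would include both neighbors of $w$, or its two nearest windows on one side. Then the link into which $w$ fell, or the first link of $R$ on that side, would be a $B$-pair. So $w$ is one of the first two accepted windows of $B$.

Finally, each release starts at most two runs.
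\end{proof}

So there are $O(n)$ seeds, and each family has depth at most $L$. It remains to show that the families rarely branch.

\begin{lemma}\label{lem:branch}
The expected number of windows that have two children expanded at ordinary gates is $O(n\log n)$.
\end{lemma}
\begin{proof}
For each gate $g$, fix a leftmost and a rightmost optimal bid of the form given by Lemma~\ref{lem:bid}. Call an inspection of $g$ \emph{unlucky} if, when it begins, one of these two bids is the bid of a run with number $k\ge2$.

This run is drawn with probability $1/(kH_m)$. By Lemma~\ref{lem:exchange}, an optimal bid cuts every window with which it is compared, so then $k-1$ runs vanish. Thus an unlucky inspection makes at least $1/(2H_m)$ runs vanish in expectation, whatever happened before. By Lemma~\ref{lem:release}, the expected number of unlucky inspections is $O(n\log n)$.

Now let $w$ be a window at $g$ with two children expanded at ordinary gates. At most one such window per gate reaches the apex $p$ in the direction of both fixed bids. For any other $w$, we may assume by symmetry that the rightmost optimal bid $\beta$ arrives from the right of the ray of $w$. Consider the moment at which the right child is taken from the heap, and let $t$ be its time. We show that the following inspection is unlucky, which proves the lemma. Suppose that it is not. It suffices to show that $\beta$ is recorded by the end of the inspection, for then the child is outbid.

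Let $\rho^*$ be the ray or limit ray that attains the time $t$. Unless it ends at $p$, Lemma~\ref{lem:dom} shows that $\beta$ meets it at a point $z^*$ and is strictly shorter there. If $\beta$ is not a side bid, let $b$ be its solid window at $g$.

\emph{Case 1: $\beta$ reaches $g$ with length less than $t$.} This is the case if $\beta$ is a side bid, if $\rho^*$ ends at $p$, or if $z^*$ lies on or behind $g$. By Lemma~\ref{lem:timely}, $\beta$ has been recorded unless $b$ has an origin that has not been released. In that event, let $\pi$ be the part of $\beta$ up to $g$.

\emph{Case 2: otherwise.} Then $z^*$ lies in front of $g$, and $\beta$ crosses $g$ at a point $x$ strictly between $\rho^*$ and the ray of $w$ to $p$. Its length there is at least $t$, and at most $w(p)-|xp|<w(x)$. So $w(x)>t$. If the left child had already been expanded, its time would be at most $t$, and convexity of $w$ on $g$ would give $w(x)\le t$. Hence the left child is still waiting.

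Choose a ray $\rho$ of the right child close to $\rho^*$. It meets $\beta$ at a point $z$ in front of $g$. Let $\pi$ follow $\beta$ to $z$ and then $\rho$ to $g$. If $\rho$ is close enough, $\pi$ is shorter than $t$. From $z$ on, $\beta$ runs between rays of $w$, so $\beta$ and $\pi$ pass the same gates.

None of the gates from $z$ to $g$ is a portal. Otherwise the last such portal would be the gate of the seed of $w$. By the family invariant, $\rho$ passes through the interval of the seed. But $\pi$ arrives at the same point with a length less than $t$ and less than that of $\rho$. This contradicts Lemma~\ref{lem:exact}.

Suppose that $b$ has no origin or a released origin. Let $g'$ be the first gate strictly after $z$. The length of $\beta$ at $z$ is less than $t$. So by Lemma~\ref{lem:timely}, the window of $\beta$ at $g'$ has been inserted. The closure of its interval contains the point where $\beta$ crosses $g'$. This point lies strictly between $\rho$ and the rays of the waiting left child. By the family invariant, it also lies in the interval of the window of $\rho$ at $g'$. The two windows are different because their rays cross at $z$. This contradicts the disjointness of the intervals.

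\emph{The hidden competitor.} In both cases we are left with the following situation. The window $b$ has an origin $b_0$ that has not been released. The path $\pi$ agrees with $\beta$ up to the portal of $b_0$, passes the same gates, and reaches $g$ with length less than $t$. By Lemma~\ref{lem:timely}, $b_0$ has been accepted. It has not been deleted, because its true ray $\beta$ reaches a vertex before it passes another portal. So $b_0$ is safe in some passage $\kappa$.

Suppose that $\kappa$ turns away from $\beta$ before $g$, say to the right. Then both $\beta$ and $\pi$ meet the left wall. The first fact excludes a link with passage $\kappa$ on the left of $b_0$, by Lemma~\ref{lem:link}(b). The second implies that the left alarm has rung. This contradicts safety.

So $\kappa$ follows $\beta$ up to $g$. Say that it turns left there. Then $\beta$ meets the right wall, so $b_0$ has no link with passage $\kappa$ on its right. Therefore it has one on its left, it is the rightmost window of that run, and $\beta$ is the bid of the run. Since the inspection is not unlucky, the run has number $1$, and $\beta$ is recorded.
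\end{proof}

We can now add up the costs. There are $\Ot(n^{3/2})$ accepted windows by Lemma~\ref{lem:exact}. Each acceptance and each release creates at most two links. Each link causes $O(1)$ insertions and alarms, and it is removed at most once. This also pays for the deletions and for the loops in the inspections.

By Lemma~\ref{lem:release}, there are $O(n)$ traces and runs, at a cost of $\Ot(L)$ each. By Lemmas~\ref{lem:release} and~\ref{lem:branch}, the expanded windows form trees of depth at most $L$ with $O(n\log n)$ leaves in expectation. Each expansion causes at most two insertions and two inspections. Settling all vertices causes $O(n)$ further operations. Hence, for a good sample, the expected running time is $\Ot(n^{3/2}+nL)=\Ot(n^{3/2})$. This leads to:

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a polyhedral surface with $n$ triangles and a vertex $s$, runs in $\Ot(n^{3/2})$ time and computes the distances from $s$ to all vertices with probability at least $1-1/n$.
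\end{theorem}
\begin{proof}
We abandon an execution if it exceeds four times the above bound on the expected time, or if an operation is undefined because the sample is not good. An execution then succeeds with probability at least $\frac23\cdot\frac34=\frac12$. For any sample, every proposal is the length of an actual path from $s$. So we make $\lceil\log_2n\rceil$ independent executions and keep the least value for each vertex.
\end{proof}

\begin{corollary}
A shortest path between two arbitrary points of a polyhedral surface with $n$ triangles can be computed in $\Ot(n^{3/2})$ time, with probability at least $1-1/n$.
\end{corollary}
\begin{proof}
Make both points vertices by subdividing $O(1)$ triangles, and apply Theorem~\ref{thm:main}. Store with each proposal the direction in which its path arrives. From the target, follow this direction backwards to the first vertex, and repeat. The result is a shortest path. It meets each triangle in at most one segment, so this takes $O(n)$ time.
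\end{proof}

\end{document}
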